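\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\KG}{\mathrm{KG}}
\newcommand{\ecd}{\mathrm{ecd}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Lower bounds of optimal order for the chromatic number of Kneser-type hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $r\ge2$ and $s\ge0$, and let $\F$ be a family of subsets of $[n]$, each with more than $s$ elements. The edges of the Kneser-type hypergraph $\KG^r(\F,s)$ are the $r$-sets of members of $\F$ with pairwise intersections of size at most $s$. Azarpendar and Jafari bounded its chromatic number from below by $\ecd^r(\F,\lfloor s/2\rfloor)/(r-1)$, where $\ecd^r$ is the equitable colorability defect. We show that the allowed intersections in fact multiply the defect. If $t\le s/2$ and $d=\ecd^r(\F,t)$ is positive, then the chromatic number is at least $c_r(s-2t+1)(d+s-2t+1)$. The same holds for their hypergraphs with a partition constraint, and there is a companion bound for $s/2<t\le s$. The order of these bounds is optimal for every $t$ when $r=2$, and for $t\le s/4$ when $r$ is any fixed integer. In particular, the generalized Kneser graph of $k$-subsets of $[2k]$ has chromatic number $\Theta(s^2)$ for large $k$, and Spencer's discrepancy theorem extends to non-additive Lipschitz set functions.
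\end{abstract}

\section{Introduction}

Fix integers $n\ge1$, $r\ge2$ and $s\ge0$, a partition $\cP=\{P_1,\dots,P_N\}$ of $[n]$ into blocks of size at most $r$, and a family $\F$ of subsets of $[n]$ with $|F|>s$ for all $F\in\F$. A set is \emph{$\cP$-admissible} if it meets every block at most once. Azarpendar and Jafari \cite{AJ} studied two $r$-uniform hypergraphs. In both, $r$ vertices form an edge when any two of them share at most $s$ elements. The vertices of $\KG^r(\F,\cP,s)$ are the admissible members of $\F$. The vertices of $\widetilde{\KG}^r(\F,\cP,s)$ are the members $F$ with
$$\sum_{j}\max\{|F\cap P_j|-1,0\}\le\lfloor s/2\rfloor .$$
When all blocks are singletons the two hypergraphs coincide, and we write $\KG^r(\F,s)$.

Let $0\le t\le s$, and let $F\subseteq_t X$ mean $|F\setminus X|\le t$. Consider disjoint sets $X_1,\dots,X_r\subseteq[n]$, with sizes differing by at most one, such that $F\subseteq_tX_a$ holds for no $F\in\F$ and no $a$. The \emph{equitable colorability defect} $\ecd^r(\F,t)$ is the least number of elements that such sets leave uncovered. The case $\ecd^r(\F)=\ecd^r(\F,0)$ was introduced by Abyazi Sani and Alishahi \cite{AA}. The pair $(\F,\cP)$ is \emph{$t$-good} if, whenever $X$ is admissible and $F\subseteq_tX$ for some $F\in\F$, the member $F$ can be chosen admissible. Every pair is $0$-good. The main result of \cite{AJ}, which extends those of \cite{AFL,Kr,AA}, is the following.

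\begin{theorem}[\cite{AJ}]\label{old}
Let $H=\widetilde{\KG}^r(\F,\cP,s)$, or let $H=\KG^r(\F,\cP,s)$ with $(\F,\cP)$ a $\lfloor s/2\rfloor$-good pair. Then
$$\chi(H)\ge\left\lceil\frac{\ecd^r(\F,\lfloor s/2\rfloor)}{r-1}\right\rceil .$$
\end{theorem}

Shaebani \cite{Sh} showed, with $r=2$, that this inequality fails if $\lfloor s/2\rfloor$ is increased. For the family $\binom{[n]}k$ of all $k$-sets, Daneshpajouh \cite{Da} obtained the bound $(n-r(k-s-1))/(r-1)$. For prime $r$, Alipour, Jafari and Shaebani \cite{AJS} recently extended his bound to all families by means of a ``complementary'' defect. Each of these bounds is a defect divided by $r-1$. Going beyond linear growth, Alipour and Jafari \cite{AlJ} deduced $\chi(\KG^2(\binom{[2k]}k,s))=\Omega(s^2/\log s)$ from the discrepancy theorem of \cite{HMMS,DF}. For $s=O(\sqrt k)$, Balogh, Cherkashin and Kiselev \cite{BCK} had colored this graph with $O(s^2)$ colors.

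Our aim is to find the true order of the bound in terms of $s$ and the defect. Below, $c_r$ is a positive constant that depends only on $r$, and $c_r\ge r^{-O(1)}$. The simplest form of the result needs no goodness assumption.

\begin{theorem}\label{simple}
If $\ecd^r(\F)>0$, then
$$\chi(\KG^r(\F,\cP,s))\ge c_r\,(s+1)\bigl(\ecd^r(\F)+s+1\bigr).$$
\end{theorem}

This is the case $t=0$ of the first of the next two theorems.

\begin{theorem}\label{main}
Let $0\le t\le\lfloor s/2\rfloor$. Let $H=\widetilde{\KG}^r(\F,\cP,s)$, or let $H=\KG^r(\F,\cP,s)$ with $(\F,\cP)$ a $t$-good pair. If $\ecd^r(\F,t)>0$, then
$$\chi(H)\ge c_r\,(s-2t+1)\bigl(\ecd^r(\F,t)+s-2t+1\bigr).$$
\end{theorem}

\begin{theorem}\label{beyond}
If $s/2<t\le s$ and $(\F,\cP)$ is $t$-good, then
$$\chi(\KG^r(\F,\cP,s))\ge c_r\,\frac{\ecd^r(\F,t)}{2t-s}.$$
\end{theorem}

For $k$-sets we gain a factor of order $s$ over the bounds of \cite{AJ,Da,AJS}, and nothing more can be gained.

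\begin{theorem}\label{complete}
Let $0\le s<k$ and $n\ge rk$, and put $\Delta=n-rk+s+1$. Then
$$\chi\Bigl(\KG^r\bigl(\tbinom{[n]}k,\cP,s\bigr)\Bigr)\ge c_r(s+1)\Delta .$$
If $n\ge36r^4(s+1)\Delta$, then this chromatic number is at most $72r^4(s+1)\Delta$.
\end{theorem}

With $r=2$ and $n=2k$, this closes the logarithmic gap between \cite{AlJ} and \cite{BCK}.

\begin{remark}
In Section \ref{examples} we show that, up to a factor depending only on $r$, Theorems \ref{main} and \ref{beyond} are optimal for every $t$ when $r=2$, and Theorem \ref{main} is optimal for every $r$ when $t\le s/4$. The constant $c_r$ is small, so Theorem \ref{old} remains numerically better when $s-2t$ is small. We also do not claim to exceed the bound of \cite{AJS} for every individual family.
\end{remark}

All of these lower bounds come from one statement about simplicial complexes, that is, families closed under taking subsets. The following notion goes back to Blagojevi\'c, Frick and Ziegler \cite{BFZ}.

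\begin{definition}
A simplicial complex $\D$ on a finite set $V$ is \emph{$r$-unavoidable} if among any $r$ pairwise disjoint subsets of $V$, possibly empty, at least one belongs to $\D$. For $X\subseteq V$ we put $\delta_\D(X)=\min\{|Y|: X\setminus Y\in\D\}$.
\end{definition}

Adding an element to $X$ increases $\delta_\D(X)$ by $0$ or $1$. For an indexed family of complexes $\D_i$ we write $\delta_i=\delta_{\D_i}$.

\begin{theorem}\label{key}
There is an absolute constant $\kappa\ge3$ such that the following holds with $C_r=r^\kappa$. Let $\cP$ be a partition of a finite set $V$ into blocks of size at most $r$, let $\D_1,\dots,\D_q$ be $r$-unavoidable complexes on $V$, and let $\ell>0$ be real. Then there are pairwise disjoint $\cP$-admissible sets $X_1,\dots,X_r$ such that
$$\delta_i(X_a)\le\ell\ \text{ for all } i,a,\qquad\text{and}\qquad |V\setminus(X_1\cup\dots\cup X_r)|\le C_r\,q/\ell .$$
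\end{theorem}

\begin{remark}
The proof replaces the $\Z_p$-Tucker lemma by an index argument, and it borrows several ideas. As in \cite{HMMS,DF}, topology is used to leave only $O(q)$ coordinates undecided. Those papers then round at random, which costs a logarithm. We use instead an operator built from anticommuting matrices, in the spirit of Huang's signed hypercube \cite{Hu}. Twisting such an operator and squaring it to contradict an index computation is modeled on the method of Gromov and Lawson \cite{GL}. The smoothing step rests on the Margulis--Russo formula \cite{Ru} and on a one-sided concentration inequality of Talagrand's type \cite{Ta}. We prove the versions that we need.
\end{remark}

\section{Reduction of Theorem \ref{main} and Theorem \ref{beyond}}

We first derive both theorems from Theorem \ref{key}, with $c_r=1/(120r^3C_r)$. We then reduce Theorem \ref{key} to prime $r$.

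Let $H$ be the hypergraph in either theorem, and let $d=\ecd^r(\F,t)$. We may assume that $d>0$. The hypergraph has the following property.
\begin{quote}
$(*)$ If $X$ is admissible and $F\subseteq_tX$ for some $F\in\F$, then $F'\subseteq_tX$ for some vertex $F'$ of $H$.
\end{quote}
For $\KG^r$ this is goodness. For $\widetilde{\KG}^r$ take $F'=F$, since $\sum_j\max\{|F\cap P_j|-1,0\}\le|F\setminus X|\le t\le\lfloor s/2\rfloor$.

Dealing out the elements cyclically, block after block, splits $[n]$ into $r$ admissible sets with sizes differing by at most one. Since $d>0$, property $(*)$ shows that $H$ has a vertex. Let $\F_1,\dots,\F_q$ be the color classes of a proper coloring with $q=\chi(H)\ge1$ colors, and put
$$d_i(X)=\min_{F\in\F_i}|F\setminus X|\quad(1\le i\le q),\qquad \D_0=\{X:|X|\le n/r\}.$$
The complex $\D_0$ is $r$-unavoidable. Note that two members of $\F$ sharing at most $s$ elements are necessarily distinct.

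\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma=s-2t+1$ and $\D_i=\{X:d_i(X)>s/2\}$ for $1\le i\le q$. Suppose that $X_1,\dots,X_r$ are disjoint, and that $F_a\in\F_i$ satisfy $|F_a\setminus X_a|\le s/2$. Then $F_a\cap F_b\subseteq(F_a\setminus X_a)\cup(F_b\setminus X_b)$ for $a\ne b$, so the $F_a$ form a monochromatic edge. Hence $\D_i$ is $r$-unavoidable. Also $d_i(X)\ge(s+1)/2-\delta_i(X)$, so
\begin{equation}\label{safe}
\delta_i(X)<\sigma/2\quad\text{implies}\quad d_i(X)>t .
\end{equation}
Apply Theorem \ref{key} to $\D_0,\dots,\D_q$ with $\ell=\sigma/(10r)$. The resulting sets satisfy $|X_a|\le n/r+\ell$, and they leave at most $u=2C_rq/\ell$ elements uncovered.

Suppose that $u\le\ell$; then $\ell\ge1$. Add each uncovered element to a set that does not yet meet its block. Fix target sizes in $\{\lfloor n/r\rfloor,\lceil n/r\rceil\}$ with sum $n$. If $X_a$ is above its target and $X_b$ is below its target, then $|X_a|>|X_b|$. So $X_a$ meets a block that $X_b$ misses, and we move the corresponding element to $X_b$. After at most $r(2\ell+1)\le3r\ell$ moves, every set has its target size and is still admissible. Moreover $\delta_i(X_a)\le2\ell+3r\ell<\sigma/2$. By \eqref{safe} and $(*)$ we get $d=0$, a contradiction.

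Thus $u>\ell$. Every $X_a$ has at least $n-u-(r-1)(n/r+\ell)\ge n/r-ru$ elements. Trim all the sets to the size of the smallest. By \eqref{safe} and $(*)$ we get $d\le r^2u$. Since $\sigma=10r\ell\le5r^2u$, we conclude that $d+\sigma\le6r^2u=120r^3C_rq/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beyond}]
For $1\le i\le q$, let $\D_i$ consist of the sets $X$ such that $d_i(X\setminus Y)>t$ for some $Y$ with $|Y|\le(r-1)(2t-s)$. We claim that this complex is $r$-unavoidable.

Suppose that $X_1,\dots,X_r$ are disjoint and none lies in $\D_i$. We choose $F_1,\dots,F_r\in\F_i$ in turn, with $F_a\subseteq_tX_a$. For $b<a$ we have $|F_b\cap X_a|\le t$. Deleting at most $2t-s$ elements of $X_a$ for each such $b$, we obtain a set $X_a'$ with $|F_b\cap X_a'|\le s-t$ for all $b<a$. As $X_a\notin\D_i$, some $F_a\in\F_i$ satisfies $F_a\subseteq_tX_a'$, and then $|F_a\cap F_b|\le t+(s-t)=s$. This produces a monochromatic edge and proves the claim.

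Theorem \ref{key} with $\ell=1/2$ gives disjoint admissible sets that belong to all of $\D_0,\dots,\D_q$ and leave at most $4C_rq$ elements uncovered. Further deletions make $d_i(X_a)>t$ for all $i,a$, with at most $u=4C_rq+r^2q(2t-s)$ elements uncovered. Every set now has size between $n/r-u$ and $n/r$. Trimming to equal sizes and using $(*)$, we get $d\le ru\le(2t-s)q/c_r$.
\end{proof}

The next lemma follows the reduction of \cite{AFL,Kr}. The treatment of the partition is that of \cite{AJ}.

\begin{lemma}\label{prime}
If the conclusion of Theorem \ref{key} holds for $r_1$ and $r_2$ with a given $\kappa\ge3$, then it holds for $r=r_1r_2$ with the same $\kappa$.
\end{lemma}

\begin{proof}
Let $\D_i^*$ consist of the sets $X$ such that among any $r_1$ pairwise disjoint subsets of $X$, one belongs to $\D_i$. This is an $r_2$-unavoidable complex. Cut each block of $\cP$ into at most $r_1$ pieces of size at most $r_2$. Apply the case $r_2$ to this finer partition and the complexes $\D_i^*$, with $\ell/2$ in place of $\ell$. We obtain disjoint sets $X_1,\dots,X_{r_2}$, each meeting every block of $\cP$ in at most $r_1$ elements. We also obtain sets $Y_{i,a}$ with $|Y_{i,a}|\le\ell/2$ and $X_a\setminus Y_{i,a}\in\D_i^*$.

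The complexes $\{Z\subseteq X_a:Z\setminus Y_{i,a}\in\D_i\}$ on $X_a$ are $r_1$-unavoidable. Apply the case $r_1$ to them and to the restriction of $\cP$ to $X_a$, again with $\ell/2$. Altogether this gives $r$ disjoint admissible sets, on which every $\delta_i$ is at most $\ell$. At most $2(r_2^\kappa+r_2r_1^\kappa)q/\ell\le r^\kappa q/\ell$ elements are uncovered.
\end{proof}

\section{Proof of Theorem \ref{key}}

By Lemma \ref{prime} we may take $r=p$ prime. Adding empty blocks, we assume that the number $N$ of blocks is even and positive. All constants hidden in $O(\cdot)$ are absolute. We first fix some notation and prove three lemmas.

Put $Q=pq$ and $\Omega=\Z_p^N$. The group $\Z_p$ acts on $\Omega$ by adding multiples of $\mathbf 1=(1,\dots,1)$. The coordinates of $\R^Q$ and $\C^Q$ are indexed by the pairs $\alpha=(i,a)\in[q]\times\Z_p$, and $\Z_p$ acts by shifting $a$. Let
$$\W=\Bigl\{\omega\in[0,\infty)^N:\ \sum_j\omega_j\le\sqrt{2Q}\Bigr\}.$$
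Two points $x,y\in\Omega$ are \emph{neighbors} if they differ in exactly one coordinate $j$. In that case we put $\omega(x,y)=\omega_j$, and for all other pairs we put $\omega(x,y)=0$. Let $E$ be a finite-dimensional Hilbert space. An operator $A$ on $\C^\Omega\otimes E$ is \emph{$\omega$-local} if $\|A\|\le1$ and its blocks satisfy $\|A_{xy}\|\le\omega(x,y)$ for all $x\ne y$.

Let $U\subseteq\C^Q$ be the subspace defined by $\sum_a\xi_{i,a}=0$ for all $i$, and let $\pi$ be the orthogonal projection onto $U$. Let $S=S^+\oplus S^-$ be the exterior algebra of $U$, graded by parity. For $\xi\in\R^Q$, let $\cl(\xi)$ be the sum of exterior multiplication by $\pi\xi$ and its adjoint. This operator on $S$ is odd, self-adjoint and real-linear in $\xi$, and $\cl(\xi)^2=|\pi\xi|^2$. For $G:\Omega\to\R^Q$, let $\cl(G)$ be the block-diagonal operator on $\C^\Omega\otimes E\otimes S$ that acts by $1\otimes\cl(G(x))$ over $x$. We identify $A$ with $A\otimes1_S$.

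We use compactly supported equivariant complex $K$-theory \cite{At,Se}. Let $Z$ be a compact $\Z_p$-space, and let $\Z_p$ act trivially on $\R^N$. Let $T$ be an odd self-adjoint equivariant endomorphism of a graded vector bundle on $Z\times\R^N$, invertible outside a compact set. Its even-to-odd part defines a class $[T]\in K_{\Z_p}(Z\times\R^N)$. This class is additive, is unchanged by homotopies that stay invertible outside a compact set, and vanishes if $T$ is invertible everywhere. We need two classical facts.
\begin{itemize}
\item[(K1)] Let $E$ be the graded spinor space of dimension $2^{N/2}$, with anticommuting odd self-adjoint involutions $\gamma_1,\dots,\gamma_N$. Multiplication by $\beta=[\sum_jw_j\gamma_j]$ is an isomorphism $K_{\Z_p}(Z)\to K_{\Z_p}(Z\times\R^N)$. This is Bott periodicity \cite{ABS,Se}.
\item[(K2)] Let $Z$ be the unit sphere of $\C^{h+1}$, with $\Z_p$ acting through a nontrivial character $\lambda$. The kernel of the natural map from the representation ring $R(\Z_p)$ to $K_{\Z_p}(Z)$ is the ideal generated by $(1-\lambda)^{h+1}$ \cite[\S2.7]{At}.
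\end{itemize}

\begin{lemma}[Index lemma]\label{index}
Let $G:\W\times\Omega\to\R^Q$ be continuous and equivariant in the second variable, with $|\pi G|\ge\varepsilon>0$ everywhere. Then there are $\omega\in\W$ and an $\omega$-local operator $A$ such that
$$\bigl\|[A,\cl(G(\omega,\cdot))]\bigr\|\ge\varepsilon/2 .$$
\end{lemma}

\begin{proof}
By scaling we may take $\varepsilon=1$. Suppose that all these commutators have norm less than $1/2$. Let $h=\dim_\C U=(p-1)q$, let $Z=S^{2h+1}$ be as in (K2), and let $E$ be as in (K1), with trivial group action.

\smallskip\noindent\textbf{Step 1: a family of local operators.}
The $N$-tuples of probability vectors on $\Z_p$ form a polytope, a product of $N$ simplices, on which $\Z_p$ acts by shifts. Its $(2h+1)$-skeleton is $2h$-connected, and $Z$ is a free $\Z_p$-complex of dimension $2h+1$. So there is an equivariant map from $Z$ to this skeleton. Taking square roots of the entries, we get unit vectors $\nu_1(z),\dots,\nu_N(z)\in\C^{\Z_p}$ that depend continuously and equivariantly on $z\in Z$. For each $z$, at most $2h+1\le2Q$ of them are not standard basis vectors.

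Let $\Pi_j(z)$ be the orthogonal projection onto $\nu_j(z)$, acting on the $j$th factor of $\C^\Omega=(\C^{\Z_p})^{\otimes N}$. For $(z,w)\in Z\times\R^N$ define
$$D(z,w)=\sum_{j=1}^N\Bigl(w_j\Pi_j(z)+|w_j|\bigl(1-\Pi_j(z)\bigr)\Bigr)\otimes\gamma_j .$$
The first tensor factors commute with one another and have squares $w_j^2$. Hence $D^2=|w|^2$. Put
$$\omega_j(z,w)=\frac{2|w_j|}{1+|w|}\,\max_{a\ne b}\nu_j(z)_a\,\nu_j(z)_b .$$
The maximum is at most $1/2$, and it is nonzero for at most $2Q$ indices $j$. So $\omega(z,w)\in\W$ by Cauchy--Schwarz. The map $\omega(z,w)$ is continuous and invariant, and $D/(1+|w|)$ is $\omega(z,w)$-local.

\smallskip\noindent\textbf{Step 2: the class of $D$.}
Decompose $\C^\Omega$ into the joint eigenbundles of the $\Pi_j$. On the bundle where $\Pi_j=1$ exactly for $j\in I$, we have
$$D=\sum_{j\in I}w_j\gamma_j+\sum_{j\notin I}|w_j|\gamma_j .$$
If some $j\notin I$, then deforming $|w_j|$ linearly to $|w_j|+1$ makes this operator invertible everywhere, so its class is zero. For $I=[N]$ the eigenbundle is a line bundle with the nonvanishing equivariant section $\bigotimes_j\nu_j(z)$. Therefore $[D]=\beta$.

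\smallskip\noindent\textbf{Step 3: twisting.}
Let $\Gamma=\pm1$ on $S^\pm$, let $B=\cl(G(\omega(z,w),\cdot))$, and put $T=D\otimes\Gamma+B$. This operator is equivariant and self-adjoint, and it is odd for the product grading of $E\otimes S$. Since $B$ is uniformly bounded and $D^2=|w|^2$, shrinking $B$ to zero is an allowed homotopy. Thus
$$[T]=\beta\cdot\bigl([S^+]-[S^-]\bigr).$$
On the other hand, $B$ anticommutes with $\Gamma$, so
$$T^2=|w|^2+|\pi G|^2+\Gamma[D,B]\ge|w|^2+1-\tfrac12(1+|w|)>0 .$$
Hence $[T]=0$. By (K1) and (K2), the element $[S^+]-[S^-]$ of $R(\Z_p)$ is divisible by $(1-\lambda)^{h+1}$.

Evaluate characters at a generator of $\Z_p$, and let $\zeta$ be the value of $\lambda$. The representation $U$ is a sum of $h$ nontrivial characters. So the value of $[S^+]-[S^-]$ is a product of $h$ factors $1-\zeta^b$ with $p\nmid b$. In $\Z[\zeta]$ each factor is a unit times $1-\zeta$, and $1-\zeta$ is not a unit. The product is therefore not divisible by $(1-\zeta)^{h+1}$, a contradiction.
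\end{proof}

\begin{lemma}[Commutator lemma]\label{comm}
Let $A$ be $\omega$-local, let $G:\Omega\to\R^Q$, and let $k,\Lambda>0$. Suppose that for every $x\in\Omega$:
\begin{enumerate}
\item at most $k$ of the functions $G_\alpha$ are nonzero at $x$ or at some neighbor of $x$;
\item $\sum_y\omega(x,y)\,|G(y)-G(x)|^2\le\Lambda$.
\end{enumerate}
Then $\|[A,\cl(G)]\|\le2k^{1/4}\Lambda^{1/2}$.
\end{lemma}

\begin{proof}
Write $\xi^{xy}=G(y)-G(x)$. The blocks of the commutator are $A_{xy}\otimes\cl(\xi^{xy})$. Fix $\eta>0$. Let $g$ be a standard Gaussian vector in $\R^Q$, and let $J_g$ be the unitary operator of multiplication by $\exp(\mathrm i\langle g,G(x)\rangle/\eta)$. The operator
$$M_\alpha=-\mathrm i\eta\,\E\bigl[g_\alpha J_g^*AJ_g\bigr]\qquad\text{has blocks}\qquad \xi^{xy}_\alpha\, e^{-|\xi^{xy}|^2/2\eta^2}A_{xy}.$$
The random variables $g_\alpha$ are orthonormal. So Bessel's inequality gives $\sum_\alpha\|M_\alpha\psi\|^2\le\eta^2\|\psi\|^2$ for every $\psi\in\C^\Omega\otimes E\otimes S$.

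Let $\Pi_\alpha$ be the coordinate projection onto the support of $G_\alpha$ together with its neighbors. Then $M_\alpha=\Pi_\alpha M_\alpha$, and $\sum_\alpha\Pi_\alpha\le k$ by the first hypothesis. Put $M=\sum_\alpha M_\alpha\otimes\cl(\mathbf e_\alpha)$, where the $\mathbf e_\alpha$ are the standard basis vectors. Since $\|\cl(\mathbf e_\alpha)\|\le1$, all unit vectors $\phi,\psi$ satisfy
$$|\langle\phi,M\psi\rangle|\le\sum_\alpha\|\Pi_\alpha\phi\|\,\|M_\alpha\psi\|\le\sqrt k\,\eta .$$
As $1-e^{-u^2/2}\le u$ for $u\ge0$, the blocks of $[A,\cl(G)]-M$ have norm at most $\omega(x,y)|\xi^{xy}|^2/\eta$. These bounds form a symmetric matrix with row sums at most $\Lambda/\eta$. Hence $\|[A,\cl(G)]\|\le\sqrt k\,\eta+\Lambda/\eta$. Take $\eta=\Lambda^{1/2}k^{-1/4}$.
\end{proof}

\begin{lemma}[Smoothing lemma]\label{smooth}
Let $\D$ be a $p$-unavoidable complex on $V$, let $L\ge2$, and let $\rho\in[0,\infty)^V$. There is a function $f:2^V\to[0,\infty)$, depending continuously on $\rho$, with the following properties.
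\begin{enumerate}
\item[(a)] Adding an element to $X$ increases $f(X)$ by an amount in $[0,1]$.
\item[(b)] Among any $p$ pairwise disjoint sets, one satisfies $f\le L\log p$.
\item[(c)] $\sum_{v\in V}\rho_v\,|f(X\triangle\{v\})-f(X)|\le pL\,e^{(f(X)+1)/L}$ for every $X$.
\item[(d)] If $Y$ contains each $v$ independently with probability $1-e^{-4\rho_v}$, then $\E\,2^{\delta_\D(X\setminus Y)}\le2^{f(X)}$ for every $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in[0,1]^V$, let $R_y$ be the random set that contains each $v$ independently with probability $y_v$. The function $\Phi(y)=\E\,e^{-\delta_\D(R_y)/L}$ takes values in $(0,1]$, and it is affine and non-increasing in each variable. For $1\le u\le2$ put
$$y_v(X,u)=\begin{cases}e^{-u\rho_v}&\text{if }v\in X,\\ (e^{-u\rho_v}-e^{-2\rho_v})/p&\text{if }v\notin X,\end{cases}$$
and define
$$z(X)=\int_1^2\Phi(y(X,u))\,du,\qquad f(X)=-L\log z(X).$$

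(a) Adding $v$ to $X$ raises $y_v$ and changes no other coordinate. The random sets can be coupled so that at most the element $v$ is gained. Hence $e^{-1/L}z(X)\le z(X\cup\{v\})\le z(X)$.

(b) If the sets $X_a$ are disjoint, then $\sum_ay_v(X_a,u)\le2e^{-\rho_v}-e^{-2\rho_v}\le1$ for every $v$. So the $p$ random sets can be coupled to be disjoint, and then one of them lies in $\D$. Thus $\sum_az(X_a)\ge1$.

(c) Replacing $X$ by $X\triangle\{v\}$ changes $y_v$ by at most $e^{-u\rho_v}$. Also $-\partial y_v/\partial u\ge\rho_ve^{-u\rho_v}/p$, whether or not $v\in X$. Therefore
\begin{align*}
\sum_v\rho_v\bigl|\Phi(y(X\triangle\{v\},u))-\Phi(y(X,u))\bigr|
&\le\sum_v\rho_ve^{-u\rho_v}\,|\partial_v\Phi(y(X,u))|\\
&\le p\,\frac{d}{du}\Phi(y(X,u)).
\end{align*}
Integration gives $\sum_v\rho_v|z(X\triangle\{v\})-z(X)|\le p$. By (a), all these values of $z$ are at least $e^{-(f(X)+1)/L}$. Now (c) follows from the mean value theorem.

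(d) Let $y^2$ denote the coordinatewise square of $y$. We claim that every function $\varphi$ with property (a) satisfies
\begin{equation}\label{tal}
\E\,2^{\varphi(R_{y^2})}\cdot\E\,2^{-\varphi(R_y)}\le1 .
\end{equation}
For one coordinate, put $b=2^{\varphi(\{v\})-\varphi(\emptyset)}-1\in[0,1]$. The left side equals $(1+y^2b)(1+(1-y)b)/(1+b)$. This is at most $1$, because $y^2+1-y+y^2(1-y)b\le1$. In general, let $\varphi'$ be $-\log_2$ of the expectation of $2^{-\varphi}$ over the first coordinate, taken with probability $y_1$. Then $\varphi'$ has property (a). By the case of one coordinate, the expectation of $2^\varphi$ over that coordinate with probability $y_1^2$ is at most $2^{\varphi'}$. Induction applied to $\varphi'$ proves \eqref{tal}.

Now take $y=y(X,2)$, so that $X\setminus Y$ is distributed as $R_{y^2}$. Since $\Phi(y(X,u))$ is non-decreasing in $u$, we have $z(X)\le\Phi(y)$. As $L\log2\ge1$, Jensen's inequality gives
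$$2^{-f(X)}\le\Phi(y)^{L\log2}\le\E\,2^{-\delta_\D(R_y)}.$$
Together with \eqref{tal}, this proves (d).
\end{proof}

We can now prove the theorem for $r=p$.

\begin{proof}[Proof of Theorem \ref{key}]
Suppose first that $\ell\ge\ell_0:=15(12+\log p)$. Put
$$L=\frac{\ell}{12+\log p}\ge15,\qquad K=K_0p^4,\qquad\tau=\frac{K\sqrt Q}{L},$$
where $K_0$ is a large absolute constant, fixed in Step 3.

\smallskip\noindent\textbf{Step 1: functions on $\Omega$.}
Choose injections $\iota_j:P_j\to\Z_p$. For $x\in\Omega$ and $a\in\Z_p$ let
$$X_a(x)=\bigcup_j\{v\in P_j:\iota_j(v)+x_j=a\}.$$
These $p$ sets are admissible and partition $V$, and $X_{a+1}(x+\mathbf1)=X_a(x)$. Given $\omega\in\W$, put $\rho_v=\tau\omega_j$ for $v\in P_j$. Let $f_i$ be the function that Lemma \ref{smooth} gives for $\D_i$. For $\alpha=(i,a)$ write $f_\alpha(x)=f_i(X_a(x))$, suppressing the dependence on $\omega$.

Changing $x_j$ removes at most one element $v\in P_j$ from $X=X_a(x)$ and inserts at most one element $v'\in P_j$. The new value of $f_\alpha$ lies between $f_i(X\setminus\{v\})$ and $f_i(X\cup\{v'\})$. Each element of $V$ is involved in this way for at most $p-1$ neighbors of $x$. So (a) and (c) give $|f_\alpha(y)-f_\alpha(x)|\le1$ for neighbors $x,y$, and
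\begin{equation}\label{grad}
\sum_y\omega(x,y)\,|f_\alpha(y)-f_\alpha(x)|\le\frac{p^2L}{\tau}\,e^{(f_\alpha(x)+1)/L}.
\end{equation}
For $m\ge0$ define
$$k_m=64^{-m}Q,\qquad b_m=1+2^{-m}L,\qquad\theta_m=L\log p+5(b_1+\dots+b_m).$$
Note that $\theta_m\le L\log p+5L+5m$. We claim that some pair $(\omega,x)$ satisfies
\begin{equation}\label{count}
|\{\alpha:f_\alpha(x)\ge\theta_m\}|\le k_m\qquad\text{for all }m\ge0 .
\end{equation}
In Steps 2 and 3 we assume the contrary and contradict Lemma \ref{index}.

\smallskip\noindent\textbf{Step 2: an equivariant map with no zero.}
For $m\ge1$ define the following functions of $(\omega,x)$, where $u_+=\max\{u,0\}$:
\begin{gather*}
\mu^m_\alpha=\min\{1,e^{(f_\alpha-\theta_m)/b_m}\},\qquad\Sigma^m=\sum_\alpha\mu^m_\alpha,\\
G^m_\alpha=\frac1{\sqrt{k_m}}\Bigl(\mu^m_\alpha-\frac12-\frac{\Sigma^m}{512k_m}\Bigr)_+ .
\end{gather*}
If $G^m_\alpha\ne0$, then $\mu^m_\alpha>1/2$ and $1/2<\Sigma^m<256k_m$, and in particular $f_\alpha>\theta_0$. So only finitely many $G^m$ are nonzero, and $G=\sum_{m\ge1}G^m$ is continuous and equivariant. By (b), at every point and for every $i$ there is an $a$ with $G_{i,a}=0$. Cauchy--Schwarz then gives $(\sum_aG_{i,a})^2\le(p-1)\sum_aG_{i,a}^2$. Hence $|\pi G|^2\ge|G|^2/p$.

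Fix $(\omega,x)$, and let $m$ be the least index at which \eqref{count} fails. Then $m\ge1$, since $k_0=Q$. At most $64k_m$ indices have $f_\alpha\ge\theta_{m-1}$. For $1\le j<m$, at most $64^{j+1}k_m$ indices have $\theta_{m-j-1}\le f_\alpha<\theta_{m-j}$, and for these $\mu^m_\alpha\le e^{-5j}$. The remaining indices number at most $64^mk_m$, and for these $\mu^m_\alpha\le e^{-5m}$. Thus
$$\Sigma^m\le64k_m\sum_{j\ge0}(64e^{-5})^j\le128k_m .$$
More than $k_m$ indices have $\mu^m_\alpha=1$, and each of them has $G^m_\alpha\ge1/(4\sqrt{k_m})$. All entries of all the $G^m$ are non-negative, so $|G|\ge1/4$. We conclude that
\begin{equation}\label{low}
|\pi G|\ge\frac1{4\sqrt p}\qquad\text{everywhere.}
\end{equation}

\smallskip\noindent\textbf{Step 3: the commutators are small.}
Fix $\omega$ and $m\ge1$. We check the hypotheses of Lemma \ref{comm} for $G^m$ at a point $x$. We may assume that $G^m$ is nonzero at $x$ or at a neighbor of $x$.

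Since $b_m\ge1$, each $\mu^m_\alpha$, and therefore also $\Sigma^m$, changes by a factor of at most $e$ between neighbors. So $\Sigma^m(x)\le256e\,k_m$. If $G^m_\alpha$ is nonzero at $x$ or at a neighbor, then $\mu^m_\alpha(x)\ge1/(2e)$. There are thus at most $512e^2k_m$ such indices $\alpha$.

For a neighbor $y$, put $\varepsilon_\alpha(y)=|\mu^m_\alpha(y)-\mu^m_\alpha(x)|$. Then
$$\varepsilon_\alpha(y)\le\frac{e}{b_m}\,\mu^m_\alpha(x)\,|f_\alpha(y)-f_\alpha(x)|,$$
and $\varepsilon_\alpha(y)=0$ if $f_\alpha(x)\ge\theta_m+1$. In particular $\varepsilon_\alpha(y)=O(1/b_m)$ and $\sum_\alpha\varepsilon_\alpha(y)=O(k_m/b_m)$. Only $O(k_m)$ coordinates of $G^m$ can change, so
\begin{align*}
|G^m(y)-G^m(x)|^2&\le\frac2{k_m}\sum_\alpha\varepsilon_\alpha(y)^2+O(k_m^{-2})\Bigl(\sum_\alpha\varepsilon_\alpha(y)\Bigr)^2\\
&\le O\Bigl(\frac1{k_mb_m}\Bigr)\sum_\alpha\varepsilon_\alpha(y).
\end{align*}
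By \eqref{grad},
$$\sum_y\omega(x,y)\sum_\alpha\varepsilon_\alpha(y)\le\frac{e\,\Sigma^m(x)}{b_m}\cdot\frac{p^2L}{\tau}\,e^{(\theta_m+2)/L}.$$
Since $L\ge15$, we have $e^{\theta_m/L}\le pe^52^{m/2}$. Also $b_m\ge2^{-m}L$. Hence the second hypothesis of Lemma \ref{comm} holds with
$$\Lambda=O\Bigl(\frac{p^3L\,2^{m/2}}{\tau b_m^2}\Bigr)=O\Bigl(\frac{p^3\,2^{5m/2}}{K\sqrt Q}\Bigr).$$
As $\sqrt{k_m}=2^{-3m}\sqrt Q$, every $\omega$-local operator $A$ satisfies
$$\|[A,\cl(G^m)]\|=O\bigl(2^{-m/4}\sqrt{p^3/K}\bigr).$$
Summing over $m$ gives $\|[A,\cl(G)]\|=O(1/\sqrt{K_0p})$. For a large enough $K_0$ this is less than $1/(8\sqrt p)$, which contradicts \eqref{low} and Lemma \ref{index}. This proves the claim.

\smallskip\noindent\textbf{Step 4: deleting elements.}
Fix $(\omega,x)$ satisfying \eqref{count}. Let $m_0=\lceil\log_2L\rceil$ and $\theta=\theta_{m_0}$. Then $\theta\le L(10+\log p)$, so $\lfloor\ell\rfloor\ge\theta+L$. Since $\theta_{m+1}-\theta_m\le10$ for $m\ge m_0$,
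$$\sum_\alpha(f_\alpha(x)-\theta)_+\le\sum_{m\ge m_0}10k_m\le11Q/L .$$
Let $Y$ be the random set in (d). Then $\E|Y|\le4\sum_v\rho_v\le4p\tau\sqrt{2Q}\le6pKQ/L$. For $\alpha=(i,a)$ put $\delta_\alpha=\delta_i(X_a(x)\setminus Y)$. The inequality $u_+\le2^u$ gives
$$(\delta_\alpha-\lfloor\ell\rfloor)_+\le(f_\alpha(x)-\theta)_++2^{\delta_\alpha-f_\alpha(x)-L}.$$
By (d), the last term has expectation at most $2^{-L}\le1/L$. So some $Y$ satisfies
$$|Y|+\sum_\alpha(\delta_\alpha-\lfloor\ell\rfloor)_+\le(6pK+12)Q/L=O(p^7q/\ell).$$
Delete $Y$ from the sets $X_a(x)$. For each $\alpha=(i,a)$, deleting $(\delta_\alpha-\lfloor\ell\rfloor)_+$ suitable further elements from the $a$th set brings $\delta_i$ down to at most $\ell$. Other deletions cannot raise it again. The remaining sets are disjoint and admissible, and they leave $O(p^7q/\ell)$ elements uncovered.

Finally, let $\ell<\ell_0$. Use the result for $\ell_0$, and then delete at most $pq\ell_0$ more elements to make every $\delta_i(X_a)$ zero. The number of uncovered elements is again $O(p^7q/\ell)$. So the theorem holds for all primes with an absolute constant $\kappa$.
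\end{proof}

\section{A sharpening of a theorem on non-additive discrepancy}

A set function is \emph{$1$-Lipschitz} if adding an element changes its value by at most one. Spencer \cite{Sp} proved that $q$ additive functions of this kind have discrepancy $O(\sqrt q)$, and Hadamard matrices show that this is optimal. Without additivity, the bound $O(\sqrt{q\log q})$ was proved by Hollender, Manurangsi, Meka and Suksompong \cite{HMMS} and by Dupr\'e la Tour and Fujii \cite{DF}. The latter authors asked whether the logarithm is needed, even for two parts. For two parts it is not.

\begin{theorem}
If $\varphi_1,\dots,\varphi_q:2^{[n]}\to\R$ are $1$-Lipschitz, then some $X\subseteq[n]$ satisfies $|\varphi_i(X)-\varphi_i(X^c)|=O(\sqrt q)$ for all $i$.
\end{theorem}

\begin{proof}
Put $\varphi_0=0$ and $\psi_i(X)=\varphi_i(X)-\varphi_i(X^c)+|X|-|X^c|$ for $0\le i\le q$. Adding an element increases $\psi_i$ by an amount in $[0,4]$, and $\psi_i(X^c)=-\psi_i(X)$. Hence $\D_i=\{X:\psi_i(X)\le0\}$ is a $2$-unavoidable complex. Apply Theorem \ref{key} with singleton blocks and $\ell=\sqrt{q+1}$, and add the uncovered elements to one of the two sets. We obtain a set $X$ such that $\delta_i(X)$ and $\delta_i(X^c)$ are at most $(1+C_2)\ell$ for all $i$. Thus $|\psi_i(X)|\le4(1+C_2)\ell$. It remains to note that $\varphi_i(X)-\varphi_i(X^c)=\psi_i(X)-\psi_0(X)$.
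\end{proof}

\section{Examples}\label{examples}

We now show that the bounds have the right order. The construction applies the Hadamard coloring of \cite{BCK} to several groups of elements separately.

\begin{lemma}\label{had}
Let $1\le b\le\Delta$ be integers, let $g=\lceil\Delta/b\rceil$, and let $h$ be the least power of $2$ with $h\ge9r^4b^2$. Suppose that all but fewer than $r$ elements of $[n]$ are divided into $gh$ cells, each of size congruent to $1$ modulo $r$. Then there is a family $\mathcal S$ of at most $72r^4b\Delta$ non-empty unions of cells with the following property. Every $X\subseteq[n]$ with $|X|\ge(n-\Delta)/r$ satisfies
$$|X\cap S|\ge|S|/r+rb/2\qquad\text{for some }S\in\mathcal S .$$
\end{lemma}

\begin{proof}
Arrange the cells in $g$ groups of $h$. Each row of a Hadamard matrix of order $h$ splits each group into two unions of cells. Let $\mathcal S$ consist of the non-empty sets that arise. Since $gh\le36r^4b\Delta$, we have $|\mathcal S|\le72r^4b\Delta$.

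Given $X$, put $\varepsilon(S)=|X\cap S|-|S|/r$. The sum of $\varepsilon$ over all cells is at least $-\Delta-r$. So its sum over some group is at least $-b-r\ge-2rb$. Every cell has $|\varepsilon|\ge1/r$. By orthogonality of the rows, some row splits this group into two sets whose values of $\varepsilon$ differ by at least $\sqrt h/r\ge3rb$. The larger of the two values is at least $rb/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
The lower bound is Theorem \ref{simple}, because $\ecd^r(\binom{[n]}k)=n-r(k-1)$. For the upper bound, apply Lemma \ref{had} with $b=s+1$. The assumption on $n$ gives $n\ge gh$, so we can take $gh-1$ singleton cells and one further cell. Color each $k$-set by a set $S\in\mathcal S$ that the lemma provides for it. If $F_1,\dots,F_r$ formed an edge of color $S$, we would have
$$|S|\ge\sum_a|F_a\cap S|-\binom r2s\ge|S|+\frac{r^2(s+1)}2-\binom r2s>|S|,$$
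which is impossible.
\end{proof}

\begin{remark}
For this family and $t\le s/4$, the right side in Theorem \ref{main} is at least $c_r(s+1)\Delta/4$. So Theorem \ref{main} has optimal order in this range for every fixed $r$.
\end{remark}

For graphs, the order is optimal throughout the range $0\le t\le s$.

\begin{theorem}
\begin{enumerate}
\item Let $0\le t\le s/2$, $\sigma=s-2t+1$ and $\Delta\ge\sigma$. There is a family $\F$ with $\ecd^2(\F,t)>\Delta$ and $\chi(\KG^2(\F,s))\le1152\,\sigma\Delta$.
\item Let $s/2<t\le s$ and $q\ge1$. There is a family $\F$ with $\ecd^2(\F,t)\ge(2t-s+1)q$ and $\chi(\KG^2(\F,s))=q$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, use Lemma \ref{had} with $r=2$ and $b=\sigma$, where $[n]$ consists of $gh$ cells of size $2s+1$. Let $\F$ consist of the subsets of $S$ of size $\lfloor(|S|+s)/2\rfloor+1$, for all $S\in\mathcal S$. These sets have more than $s$ elements, and two of them coming from the same $S$ share more than $s$ elements. Hence $\chi(\KG^2(\F,s))\le|\mathcal S|\le1152\,\sigma\Delta$.

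If two disjoint sets leave at most $\Delta$ elements uncovered, then the larger one, $X$, satisfies $|X\cap S|\ge|S|/2+\sigma$ for some $S\in\mathcal S$. So some $F\in\F$ has $|F\setminus X|\le(s/2+1-\sigma)_+\le t$. Hence $\ecd^2(\F,t)>\Delta$.

The second part is Shaebani's example \cite{Sh}. Let $\F$ consist of $q$ disjoint sets of size $s+1$, so that the graph is complete. Each of $X_1,X_2$ may contain at most $s-t$ elements of each member. Thus at least $2t-s+1$ elements of each member are uncovered.
\end{proof}

Two questions are left open. One is the correct dependence of $c_r$ on $r$. The other is the correct order of the bound when $r\ge3$ and $t$ is close to $s/2$ or larger.

\begin{thebibliography}{99}

\bibitem{AA} R. Abyazi Sani and M. Alishahi, A new lower bound for the chromatic number of general Kneser hypergraphs, \emph{European J. Combin.} 71 (2018).

\bibitem{AlJ} S. Alipour and A. Jafari, Balanced fair division and generalized Kneser graphs, arXiv:2611.04486.

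\bibitem{AJS} S. Alipour, A. Jafari and S. Shaebani, Generalized Kneser hypergraphs and a new variant of colorability defect, arXiv:2611.38200.

\bibitem{AFL} N. Alon, P. Frankl and L. Lov\'asz, The chromatic number of Kneser hypergraphs, \emph{Trans. Amer. Math. Soc.} 298 (1986).

\bibitem{At} M. F. Atiyah, \emph{$K$-Theory}, Benjamin, 1967.

\bibitem{ABS} M. F. Atiyah, R. Bott and A. Shapiro, Clifford modules, \emph{Topology} 3, suppl. 1 (1964).

\bibitem{AJ} S. Azarpendar and A. Jafari, Lower bounds for the chromatic number of certain Kneser-type hypergraphs, arXiv:2009.05969.

\bibitem{BCK} J. Balogh, D. Cherkashin and S. Kiselev, Coloring general Kneser graphs and hypergraphs via high-discrepancy hypergraphs, arXiv:1805.09394.

\bibitem{BFZ} P. V. M. Blagojevi\'c, F. Frick and G. M. Ziegler, Tverberg plus constraints, \emph{Bull. Lond. Math. Soc.} 46 (2014).

\bibitem{Da} H. R. Daneshpajouh, On the chromatic number of generalized Kneser hypergraphs, arXiv:1805.11421.

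\bibitem{DF} M. Dupr\'e la Tour and K. Fujii, Discrepancy and fair division for non-additive valuations, arXiv:2509.16802.

\bibitem{GL} M. Gromov and H. B. Lawson, Spin and scalar curvature in the presence of a fundamental group I, \emph{Ann. of Math.} 111 (1980).

\bibitem{HMMS} A. Hollender, P. Manurangsi, R. Meka and W. Suksompong, Discrepancy beyond additive functions with applications to fair division, arXiv:2509.09252.

\bibitem{Hu} H. Huang, Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture, \emph{Ann. of Math.} 190 (2019).

\bibitem{Kr} I. K\v r\'\i\v z, Equivariant cohomology and lower bounds for chromatic numbers, \emph{Trans. Amer. Math. Soc.} 333 (1992); correction, ibid. 352 (2000).

\bibitem{Ru} L. Russo, On the critical percolation probabilities, \emph{Z. Wahrsch. Verw. Gebiete} 56 (1981).

\bibitem{Se} G. Segal, Equivariant $K$-theory, \emph{Publ. Math. IH\'ES} 34 (1968).

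\bibitem{Sh} S. Shaebani, Regarding equitable colorability defect of hypergraphs, arXiv:2212.01358.

\bibitem{Sp} J. Spencer, Six standard deviations suffice, \emph{Trans. Amer. Math. Soc.} 289 (1985).

\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995).

\end{thebibliography}

\end{document}
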